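# Exotic quotients of real algebraic surfaces by complex conjugation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct simply connected real algebraic surfaces whose quotients by complex conjugation are irreducible 4-manifolds homeomorphic, but not diffeomorphic, to connected sums of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$. Thus such quotients need not be smoothly standard, even for complete intersections. Our quotients are complex surfaces with the orientation reversed. Every nonsingular surface in $\mathbb{CP}^3$ occurs among them, including the K3 surface.

## §1. Introduction

**Theorem A.**

1. *For every odd $n\ge7$ there is a nonsingular real complete intersection $X\subset\mathbb{CP}^{n-1}$ of $n-4$ quadrics and a quartic such that $X/\mathrm{conj}$ is irreducible, and is homeomorphic but not diffeomorphic to a connected sum $a\,\mathbb{CP}^2\#b\,\overline{\mathbb{CP}}{}^2$. For $n=7$ we have $(a,b)=(63,15)$.*
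2. *For every $r$ there are simply connected real surfaces $X_1,\dots,X_r$ whose quotients are simply connected, irreducible, all homeomorphic, and pairwise non-diffeomorphic.*

Here a *real surface* is a nonsingular complex projective surface $X$ with an anti-holomorphic involution, denoted $\mathrm{conj}$ or $c$. The quotient $X/c$ is a smooth 4-manifold, oriented by the projection from $X$. It is simply connected if $X$ is and the real part $X_{\mathbb R}=\operatorname{Fix}(c)$ is non-empty. A 4-manifold is *irreducible* if each of its smooth connected sum decompositions has a homotopy sphere as a summand.

Theorem A answers the question, going back to Donaldson [D], whether simply connected quotients $X/c$ are always smoothly standard. The expected answer was that they are *completely decomposable*, that is, connected sums of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$, or of $S^2\times S^2$. This was proved for K3 surfaces [D], for many double planes [A], [F1], for complete intersections obtained by small perturbation [F2], and for rational and Enriques surfaces [F3]. Finashin and Shustin [FS] found spin quotients of positive signature, where the intersection form already rules out complete decomposability. As far as we know, no exotic quotient was known. The irreducible manifolds of Theorem A remain counterexamples when K3 summands of either orientation are allowed.

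We obtain Theorem A by prescribing the quotient. Fix $n\ge3$ and integers $d_1,\dots,d_n\ge2$ such that $d_1=d_2=d_3=d$ and every $d_i$ divides $d$. In the weighted projective space $\mathbb P=\mathbb P(d/d_1,\dots,d/d_n)$, let $Z=Z(d_1,\dots,d_n)$ be the surface
$$z_i^{d_i}=\ell_i(z_1^d,z_2^d,z_3^d),\qquad i=4,\dots,n.$$
Here the linear forms $\ell_i$ and the three coordinates define $n$ lines in general position in $\mathbb{CP}^2$. The surface $Z$ is nonsingular (§2.1). The allowed forms make up a connected set, so the diffeomorphism type of $Z$ depends only on the $d_i$. We write $-Z$ for $Z$ with the opposite orientation.

**Theorem B.** *For every $Z=Z(d_1,\dots,d_n)$ there is a simply connected real surface $X$ with $X_{\mathbb R}\ne\varnothing$ and $X/c\cong-Z$. If $n\ge4$ and all $d_i=2$, then $X$ can be taken to be a nonsingular real complete intersection of $n-4$ quadrics and a quartic in $\mathbb{CP}^{n-1}$.*

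For example, $Z(d,d,d,d)$ is a surface of degree $d$ in $\mathbb{CP}^3$. The reversed K3 surface $-Z(2,2,2,2,2,2)$ is the quotient of a real complete intersection of multidegree $(2,2,4)$.

**Theorem B implies Theorem A.** We use three known results.

- Closed simply connected smooth 4-manifolds with isomorphic intersection forms are homeomorphic [Fr].
- A simply connected minimal surface of general type is irreducible [HK].
- The Seiberg–Witten basic classes of a minimal surface of general type with $p_g>0$ are $\pm K$ [Wi]. So the divisibility of $K$ is an invariant of the oriented smooth manifold.

Let all $d_i=2$. By Lemma 8, $Z$ is simply connected and $K_Z=(n-6)H$ for a primitive ample class $H$. For odd $n\ge7$, the surface $Z$ is therefore minimal of general type, and its intersection form is odd and indefinite. Hence $-Z$ is irreducible and homeomorphic to some $a\,\mathbb{CP}^2\#b\,\overline{\mathbb{CP}}{}^2$ with $a,b>0$. For $n=7$, Lemma 8 gives $K_Z^2=16$ and $\sigma(Z)=-48$. So $\chi(Z)=80$ and $(a,b)=(63,15)$. This proves (1).

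For (2), apply Theorem B to the surfaces of Lemma 9. They are homeomorphic and irreducible. Their signature is nonzero, so a diffeomorphism between two of them would preserve orientation. This is impossible, because their canonical classes have different divisibilities. ∎

**Remark.** The non-zero Seiberg–Witten invariants belong to the orientation of $X/c$ opposite to the one induced from $X$. So there is no conflict with vanishing theorems such as [Wa]. We do not settle the question for hypersurfaces $X\subset\mathbb{CP}^3$. Nor do we settle it for double planes with nonsingular branch curve, where it is tied to Rokhlin's conjecture [F1].

**Scheme of the proof of Theorem B.** The main idea comes from Finashin's work [F4], which continues [FKV]. A neighborhood of a sphere on which $c$ acts by a reflection has a 4-ball as its quotient. Modifications of $X$ inside such neighborhoods are therefore invisible in $X/c$. In [F4] this keeps the quotient equal to $S^4$ while the covering becomes exotic. We use it to keep an exotic quotient while a singular covering is made nonsingular.

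In §2 we present $Z$ as the quotient of the square $C\times C$ of a curve by a group $G\rtimes\mathbb Z/2$, where $\mathbb Z/2$ interchanges the factors. Such presentations of Fermat type complete intersections are due to Terasoma [T].

In §3 we reverse the complex structure of the second factor. This reverses the orientation and makes the interchange anti-holomorphic. For $C=\mathbb{CP}^1$ it is the classical fact that the quotient of an ellipsoid is $\overline{\mathbb{CP}}{}^2$ [L]. The crucial point is that all singularities of $(C\times\overline C)/G$ are real, and each is resolved by a single real curve. So the resolution has the same quotient. It is a covering of the ellipsoid branched along imaginary curves that meet their conjugates at real points; branch curves of this kind were used in [FS].

In §4 we treat the case $d=2$, where the singular surface is a nodal complete intersection and can be smoothed instead of resolved. In §5 we compute the invariants of $Z$.

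## §2. The surfaces $Z$ as quotients of a product of curves

### 2.1. A curve and a surface with the same symmetry

Let $\mu_e$ be the group of $e$-th roots of unity. Put
$$G=(\mu_{d_1}\times\dots\times\mu_{d_n})/\mu_d,$$
where $\zeta\in\mu_d$ is embedded as $(\zeta^{d/d_1},\dots,\zeta^{d/d_n})$. Let $G_i\subset G$ be the image of $\mu_{d_i}$. A non-trivial element of $\mu_d$ has its first three entries non-trivial. Hence $G_i\cong\mu_{d_i}$, and $G_i\cap G_j=1$ for $i\neq j$.

The group $G$ acts on $\mathbb P$ coordinatewise. Its orbits are the fibers of
$$\rho\colon\mathbb P\to\mathbb{CP}^{n-1},\qquad [z_i]\mapsto[z_i^{d_i}].$$
Suppose that at most two coordinates of $z\in\mathbb P$ vanish. Then $z$ lies in a chart $\{z_j=1\}\cong\mathbb C^{n-1}$ with $j\le3$, and its stabilizer is the product of those $G_i$ for which $z_i=0$. In this chart $\rho$ raises each coordinate to its power. So a submanifold transverse to all intersections of coordinate hyperplanes has a nonsingular preimage near $z$. This applies to $Z$, which is the preimage of a plane cut by the coordinate hyperplanes in $n$ lines in general position.

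Choose distinct points $p_1,\dots,p_n\in\mathbb{CP}^1$. For each $i$, choose a basis $\xi_i,\xi_i'$ of linear forms on $\mathbb C^2$ with $\xi_i(p_i)=0$. Put
$$\Lambda=\{[\xi_i(x)]\},\qquad \Pi=\{[\xi_i(x)\xi_i(y)]\},\qquad x,y\in\mathbb{CP}^1.$$
Then $\Lambda\cong\mathbb{CP}^1$ is a line in $\mathbb{CP}^{n-1}$ and $\Pi\cong\operatorname{Sym}^2\mathbb{CP}^1$ is a plane. Any three of the quadratic forms $\xi_i^2$ are linearly independent, so the coordinate hyperplanes cut $\Pi$ in lines in general position. We may therefore take
$$Z=\rho^{-1}(\Pi),\qquad\text{and we put}\qquad C=\rho^{-1}(\Lambda).$$

The curve $C$ is nonsingular, and $C\to\mathbb{CP}^1$ is a $G$-covering with stabilizer $G_i$ over $p_i$. It is connected, because the $G_i$ generate $G$.

Let $U=\mathbb{CP}^1\smallsetminus\{p_1,\dots,p_n\}$, and let $\gamma_i\in\pi=\pi_1(U)$ be standard loops around the $p_i$. The monodromy $\varphi\colon\pi\to G$ sends $\gamma_i$ to $\exp(2\pi\sqrt{-1}/d_i)\in G_i$. Comparing presentations, we see that $\ker\varphi$ is normally generated by the commutators and the elements $\gamma_i^{d_i}$.

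### 2.2. The dihedral action

Let $G$ act on $C\times C$ by $g(s,t)=(gs,g^{-1}t)$, and put $\tau(s,t)=(t,s)$. These maps generate a group $D=G\rtimes\mathbb Z/2$.

**Lemma 1.** *The map $\Phi\colon C\times C\to Z$, $\Phi(s,t)=[s_it_i]$, induces an isomorphism $(C\times C)/D\cong Z$.*

*Proof.* The map is holomorphic and $D$-invariant. It covers the projection $\mathbb{CP}^1\times\mathbb{CP}^1\to\Pi$. It is onto, since $\Phi(gs,t)=g\Phi(s,t)$.

Suppose $\Phi(s',t')=\Phi(s,t)$. After applying $\tau$ if necessary, we have $s'=gs$ and $t'=ht$ with $g,h\in G$. Then $gh$ fixes $\Phi(s,t)$. By §2.1, the stabilizer of this point is the product of the stabilizers of $s$ and $t$. So $g$ and $h$ can be chosen with $gh=1$.

Thus the induced map is a holomorphic bijection from a normal surface to a nonsingular one. It is therefore an isomorphism. ∎

Call $(s,t)$ *special* if $s$ and $t$ lie over the same point $p_i$.

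**Lemma 2.**

1. *A non-special point has trivial stabilizer in $G$. Its stabilizer in $D$ is trivial or is generated by a complex reflection of order two.*
2. *Near a special point over $p_i$ there are coordinates $a$ and $b$ on the two factors in which the stabilizer in $D$ is generated by*
$$(a,b)\mapsto(\zeta a,\zeta^{-1}b),\quad\zeta\in\mu_{e},\qquad\text{and}\qquad(a,b)\mapsto(b,a),$$
*where $e=d_i$. The functions $ab$ and $a^e+b^e$ are local coordinates on $Z$.*

*Proof.* The stabilizer of $(s,t)$ in $G$ is the intersection of the stabilizers of $s$ and $t$. It is $G_i$ at a special point over $p_i$, and is trivial at a non-special point. An element of $D\smallsetminus G$ has the form $g\tau(s,t)=(gt,g^{-1}s)$, which interchanges $s$ and $gt$. This gives (1).

At a special point we have $s=gt$ for some $g$, so the stabilizer is generated by $G_i$ and $g\tau$. Choose a coordinate $a$ near $s$ with $a^e=\xi_i/\xi_i'$, and put $b=a\circ g$. These coordinates have the stated property. The invariants of this dihedral group are freely generated by $ab$ and $a^e+b^e$, so Lemma 1 gives the last claim. ∎

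## §3. Real surfaces with a prescribed quotient

### 3.1. The quotient of a neighborhood of a real sphere

Consider an orientation preserving involution of a 4-manifold whose fixed set is a surface. We smooth the quotient so that the projection is a double branched covering, locally $(u,v)\mapsto(u,v^2)$. By uniqueness of invariant tubular neighborhoods, the result is well defined up to diffeomorphism. The construction is compatible with cutting along an invariant hypersurface.

The next lemma is the case of a single sphere in [F4, §3.1]. We include a proof.

**Lemma 3.** *Let $N$ be a $D^2$-bundle over $S^2$. Let $c$ be an orientation preserving bundle involution of $N$ covering the reflection in the equator. Then $N/c\cong D^4$.*

*Proof.* The involution acts by reflections on the fibers over the equator. So the part $N_0$ of $N$ over a band around the equator is a $D^3$-bundle over $S^1$, in which $c$ rotates every fiber by a half-turn. The quotient $N_0/c$ is again an orientable $D^3$-bundle, so it is $S^1\times D^3$.

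The rest of $N$ consists of two 2-handles, interchanged by $c$ and attached along sections of $N_0\to S^1$. Thus $N/c$ is $S^1\times D^3$ with one 2-handle attached along a section. This handle cancels the 1-handle. ∎

### 3.2. Reversing one factor

Let $\overline C$ be $C$ with the conjugate complex structure. The manifolds $C\times\overline C$ and $C\times C$ are the same, but their complex orientations are opposite. On $C\times\overline C$ the group $G$ acts holomorphically and $\tau$ is anti-holomorphic. So the projective surface
$$X_0=(C\times\overline C)/G$$
has an anti-holomorphic involution $c$ induced by $\tau$, and $X_0/c=Z$ as a topological space.

By Lemma 2, the singular points of $X_0$ are the images of the special points, and all of them are fixed by $c$. Near a special point, $(a,\bar b)$ are holomorphic coordinates on $C\times\overline C$. The group $G_i\cong\mu_e$ acts on them by scalars.

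Call a compact neighborhood of a singular point *conic* if it is $c$-invariant and its preimage in the chart $(a,b)$ has a smooth boundary meeting every ray from the origin once, transversally. Let $W$ be the complement in $X_0$ of the interiors of small conic neighborhoods of all the singular points. Multiplication by positive numbers commutes with the stabilizers. Sliding along the rays therefore shows that $(W,c)$ does not depend on the chosen neighborhoods, up to equivariant diffeomorphism.

**Lemma 4.** *Let $(X,c)$ be obtained from $(W,c)$ by attaching equivariantly to each boundary component a disc bundle as in Lemma 3. Then $X/c\cong-Z$.*

*Proof.* Around the image of each singular point in $Z$, take a small round ball in the coordinates $(w_1,w_2)=(ab,a^e+b^e)$. Multiplication of $(a,b)$ by $\lambda>0$ descends to $(w_1,w_2)\mapsto(\lambda^2w_1,\lambda^ew_2)$. The orbits of this action are transverse to round spheres. So the preimages of our balls in $X_0$ are conic, and we may use them to define $W$.

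By Lemmas 1 and 2(1), $\Phi$ induces a double branched covering from $W$ onto the complement of these balls in $Z$, with deck transformation $c$. It reverses orientation, since $\Phi$ is holomorphic on $C\times C$.

By Lemma 3, $X/c$ is thus obtained from $-Z$ by removing finitely many smooth balls and gluing balls back. Every diffeomorphism of $S^3$ extends over $D^4$ [C]. Hence $X/c\cong-Z$. ∎

### 3.3. The resolution

Blow up $C\times\overline C$ at the special points, and let $X$ be the quotient of the result by $G$. Since $G_i$ acts by scalars, it fixes the exceptional curve pointwise and acts on the blowup as a complex reflection group. So $X$ is a nonsingular projective surface. The involution $c$ lifts to it, and $X_{\mathbb R}$ contains the image of the diagonal.

**Lemma 5.** $X/c\cong-Z$.

*Proof.* The preimage in $X$ of the conic neighborhood $\{|a|^2+|b|^2\le\delta\}/\mu_e$ is a disc bundle of degree $-e$ over the exceptional curve. On it, $c$ is induced by the anti-linear map $(a,\bar b)\mapsto(b,\bar a)$, so it is a bundle involution. On the exceptional curve, with coordinate $w=a/\bar b$, it acts as the reflection $w\mapsto1/\bar w$. Now apply Lemma 4. ∎

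**Lemma 6.** *The surfaces $X$ and $Z$ are simply connected.*

*Proof.* Let $X^\circ\subset X$ be the part over $U\times U$. It is an unramified covering of $U\times U$, and
$$\pi_1(X^\circ)=\Gamma=\{(\alpha,\beta)\in\pi\times\pi:\ \varphi(\alpha)\varphi(\beta)=1\}.$$
The complement of $X^\circ$ is a complex curve, so $\Gamma\to\pi_1(X)$ is onto. Let $\Gamma_0$ be its kernel.

Take a small bidisc around $(p_i,p_i)$. Each component of its preimage in $X$ retracts onto an exceptional sphere, and so is simply connected. Therefore $\Gamma_0$ contains every element of $\Gamma$ that is conjugate in $\pi\times\pi$ to an element of $\langle\gamma_i\rangle\times\langle\gamma_i\rangle$. Since $G$ is abelian, this applies to
$$(u\gamma_iu^{-1},\gamma_i^{-1}),\qquad(\gamma_i,\gamma_i^{-1}),\qquad(\gamma_i^{d_i},1),\qquad u\in\pi.$$

So $\Gamma_0$ contains all $([u,\gamma_i],1)$ and $(\gamma_i^{d_i},1)$. It is normalized by the elements $(v,v^{-1})\in\Gamma$, and hence it contains $\ker\varphi\times1$. By symmetry it contains $1\times\ker\varphi$. The group $\Gamma/(\ker\varphi\times\ker\varphi)\cong G$ is generated by the elements $(\gamma_i,\gamma_i^{-1})$, which lie in $\Gamma_0$. Thus $\Gamma_0=\Gamma$.

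Finally, $c$ has a fixed point, so $\pi_1(X)\to\pi_1(X/c)$ is onto. By Lemma 5, $Z$ is simply connected. ∎

Lemmas 5 and 6 prove the first statement of Theorem B.

## §4. Real complete intersections

### 4.1. The equations

Let $n\ge4$ and all $d_i=2$. Then $\mathbb P=\mathbb{CP}^{n-1}$ and $\rho$ squares the coordinates. Choose the points $p_i$ so that they do not all lie on one circle.

Let $\bar\xi$ denote the linear form whose coefficients are conjugate to those of $\xi$. For small real $\varepsilon$, consider the forms of bidegree $(1,1)$ on $Q=\mathbb{CP}^1\times\mathbb{CP}^1$:
$$f_i^\varepsilon(x,y)=\xi_i(x)\bar\xi_i(y)-\varepsilon\,\xi_i'(x)\bar\xi_i'(y).$$
They satisfy $f_i^\varepsilon(\bar y,\bar x)=\overline{f_i^\varepsilon(x,y)}$.

In an affine coordinate, $f_i^0$ is proportional to $xy-\bar p_ix-p_iy+|p_i|^2$. The vectors $(1,\operatorname{Re}p_i,\operatorname{Im}p_i,|p_i|^2)$ span $\mathbb R^4$, because the $p_i$ lie on no circle or line. So for small $\varepsilon$ the forms $f_i^\varepsilon$ span all forms of bidegree $(1,1)$.

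Consequently $[f_1^\varepsilon:\dots:f_n^\varepsilon]$ embeds $Q$ as a real quadric $Q_\varepsilon$ in a real 3-dimensional projective subspace of $\mathbb{CP}^{n-1}$. The surface
$$Y_\varepsilon=\rho^{-1}(Q_\varepsilon)\subset\mathbb{CP}^{n-1}$$
is then defined by $n-4$ real quadrics and one real quartic.

### 4.2. Smoothing the real nodes

**Lemma 7.** *For small $\varepsilon>0$, the complete intersection $Y_\varepsilon$ is nonsingular, has real points, and satisfies $Y_\varepsilon/\mathrm{conj}\cong-Z$.*

*Proof.* After a local trivialization of $\mathcal O(1,1)$, the surface $Y_\varepsilon$ is given by the equations $z_i^2=f_i^\varepsilon(x,y)$, modulo the free involution $z\mapsto-z$.

The curve $f_i^0=0$ is $\{p_i\}\times\mathbb{CP}^1\cup\mathbb{CP}^1\times\{\bar p_i\}$. At any point of $Q$ other than the points $(p_i,\bar p_i)$, those $f_j^0$ that vanish have independent differentials. Over such a point $Y_0$ is nonsingular.

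At $(p_i,\bar p_i)$ we have $f_j^0=|\xi_j(p_i)|^2>0$ for $j\neq i$. So all points of $Y_0$ over it are real. Use the coordinates $\alpha=\xi_i(x)/\xi_i'(x)$ and $\beta=\bar\xi_i(y)/\bar\xi_i'(y)$, and trivialize by $\xi_i'(x)\bar\xi_i'(y)$. Near each of these points, $Y_\varepsilon$ and its real structure become
$$z^2=\alpha\beta-\varepsilon,\qquad(\alpha,\beta,z)\mapsto(\bar\beta,\bar\alpha,\bar z).\tag{$*$}$$
In particular, the only singularities of $Y_0$ are real nodes.

The map $(s,t)\mapsto[s_i\bar t_i]$ is holomorphic from $C\times\overline C$ onto $Y_0$, and it takes $\tau$ to $\mathrm{conj}$. As in Lemma 1, its fibers are the $G$-orbits. Since $Y_0$ is normal, we obtain an equivariant isomorphism $X_0\cong Y_0$. In the coordinates of Lemma 2 it reads $\alpha=a^2$, $\beta=\bar b^2$, $z=\pm a\bar b$.

Put $\alpha=v_1+\sqrt{-1}\,v_2$, $\beta=v_1-\sqrt{-1}\,v_2$ and $v_3=\sqrt{-1}\,z$. Then $(*)$ becomes
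$$v_1^2+v_2^2+v_3^2=\varepsilon,\qquad(v_1,v_2,v_3)\mapsto(\bar v_1,\bar v_2,-\bar v_3).$$
For a small fixed $\delta$, the set $|v|\le\delta$ cuts out a conic neighborhood in $Y_0$. Outside these neighborhoods, the surfaces $Y_\varepsilon$ with small real $\varepsilon$ form a smooth proper family with an involution. By the equivariant Ehresmann theorem, this part of $Y_\varepsilon$ is equivariantly diffeomorphic to $W$.

Inside, let $0<\varepsilon<\delta^2$, and write $v=v'+\sqrt{-1}\,v''$ with $v',v''\in\mathbb R^3$. The equation says that $|v'|^2-|v''|^2=\varepsilon$ and $v'\cdot v''=0$. So $v\mapsto(v'/|v'|,v'')$ identifies the part $|v|\le\delta$ of $Y_\varepsilon$ with a disc bundle in $TS^2$. The involution acts by $(v',v'')\mapsto(Rv',-Rv'')$, where $R$ changes the sign of the third coordinate. This is a bundle involution covering a reflection, and it has fixed points. Lemma 4 completes the proof. ∎

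Nonsingular complete intersection surfaces are simply connected by the Lefschetz theorem. So Lemma 7 proves the second statement of Theorem B. ∎

**Example.** The real part of $Y_\varepsilon$ is glued from $2^{n-1}$ copies of a sphere with $n$ holes. Hence its Euler characteristic is $2^{n-1}(2-n)$. For $n=7$ this is $-320$, while $\chi(Y_\varepsilon)=480$ and $\sigma(Y_\varepsilon)=-224$. The formulas for double branched coverings give the quotient Euler characteristic $(480-320)/2=80$ and signature $(-224+320)/2=48$. This agrees with Theorem A.

## §5. Homeomorphic quotients

### 5.1. The canonical class

Let $H\in H^2(Z)$ be the class of $\mathcal O(1)$, and put
$$\kappa=-3+\sum_{i=1}^n\Bigl(1-\frac1{d_i}\Bigr),\qquad|G|=\frac{d_1\cdots d_n}{d}.$$

**Lemma 8.** *The surface $Z$ is simply connected, the class $H$ is ample and primitive, and*
$$K_Z=\kappa d\,H,\qquad K_Z^2=\kappa^2|G|,\qquad\sigma(Z)=\frac{|G|}3\Bigl(3-\sum_{i=1}^n\bigl(1-d_i^{-2}\bigr)\Bigr).$$

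*Proof.* Simple connectivity is Lemma 6. The class $dH$ is the pull-back of the class of a line under the finite map $Z\to\Pi$ of degree $|G|$. So $H$ is ample and $(dH)^2=|G|$. The Euler and normal bundle sequences give an isomorphism of smooth complex bundles
$$TZ\oplus\mathbb C\oplus\mathcal O(d)^{\oplus(n-3)}\cong\bigoplus_i\mathcal O(d/d_i).$$
Taking $c_1$ and $p_1$ yields the three formulas.

We prove primitivity by induction on $n$. For $n=3$ we have $Z=\mathbb{CP}^2$. For $n>3$, forgetting the last coordinate gives a map $f\colon Z\to Z'=Z(d_1,\dots,d_{n-1})$ with $f^*H=H$. It is the quotient by the cyclic group $G_n$. This group fixes the curve $E=\{z_n=0\}$ pointwise and acts freely elsewhere. The curve $E$ is ample, hence connected.

Suppose $H=mx$ with $x\in H^2(Z)$. Since $Z$ is simply connected, $x$ is the class of a unique holomorphic line bundle $L$, and $L$ is isomorphic to its pull-back by a generator of $G_n$. The $d_n$-th iterate of such an isomorphism is a constant. After rescaling we get an action of $G_n$ on $L$.

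Over the connected curve $E$, this action is given by a single character. Twisting by the inverse character makes it trivial there, and then $L$ descends to $Z'$. So $x=f^*x'$. The map $f^*$ is injective because $H^2(Z')$ has no torsion. Hence $H=mx'$ on $Z'$, and $m=\pm1$ by induction. ∎

### 5.2. Many surfaces in one homeomorphism type

The method of the last lemma, varying the divisibility of $K$ among iterated cyclic coverings, is due to Salvetti [S]. We need to apply it within the family $Z(d_1,\dots,d_n)$.

**Lemma 9.** *For every $r$ there are $r$ surfaces $Z(d_1,\dots,d_n)$ which are minimal of general type with $p_g>0$ and $\sigma\ne0$, are all homeomorphic, and have canonical classes of pairwise distinct divisibilities.*

*Proof.* Let every $d_i$ be a power of $2$. Write $d=2^A$, and let $m_j$ be the number of indices $i$ with $d_i=2^j$. The only constraint on these numbers is $m_A\ge3$. Put
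$$u_j=(1-2^{-j},\ 1-4^{-j},\ j)\in\mathbb Q^3,\qquad\omega=(\omega_1,\omega_2,\omega_3)=\sum_jm_ju_j-(0,0,A).$$
By Lemma 8,
$$\kappa=\omega_1-3,\qquad|G|=2^{\omega_3},\qquad\sigma=\tfrac13|G|(3-\omega_2).$$
So $\omega$ determines $K^2$ and $\sigma$, and hence also $\chi$.

The vectors $u_1,u_2,u_3$ are linearly independent. The lattice $\mathcal L$ that they span contains
$$7u_1-14u_2+8u_3=(0,0,3).$$
For each of the $r$ values $A=6,9,\dots,3r+3$, choose $m_A\ge3$ with $m_Au_A\in\mathcal L$. Then $m_Au_A-(0,0,A)\in\mathcal L$. Now take a large multiple $M$ of $8$. For each of these $A$ we can write
$$M(u_1+u_2+u_3)-m_Au_A+(0,0,A)=m_1u_1+m_2u_2+m_3u_3$$
with positive integers $m_1,m_2,m_3$, which depend on $A$. Set the remaining $m_j$ equal to zero.

We obtain $r$ simply connected surfaces with the same vector $\omega=M(u_1+u_2+u_3)$. For all of them $\kappa=17M/8-3$ is the same positive integer, and $\sigma<0$. Their canonical classes $2^A\kappa H$ are ample and effective, so the surfaces are minimal of general type with $p_g>0$. These classes are even, and their divisibilities $2^A\kappa$ are distinct.

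The intersection forms are even and indefinite, with equal rank and signature. They are therefore isomorphic, and the surfaces are homeomorphic by [Fr]. ∎
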